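\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\wt}{\mathsf{wt}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\gr}{gr}
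\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\SL}{SL}

\title[Weights and adjustment matrices]{Weights and adjustment matrices of \\ blocks of Ariki-Koike algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20C08, 20C30, 16G20}

\begin{document}

\begin{abstract}
Fix a quantum characteristic $e\geq 2$ and a multicharge. We show that for every sufficiently large prime $p$ there is a block of an Ariki-Koike algebra, of weight $O((\log p)^2)$, whose decomposition matrices in characteristics $p$ and zero are different. The bound is uniform in $e$. Thus James's conjecture for the Iwahori-Hecke algebras of type $A$ fails for each fixed $e$, including $e=2$ and $e=3$, in all large characteristics, and no bound that is polynomial in the weight can repair it. For $e=2$ and level at least seven, we obtain such examples among the RoCK blocks as well.
\end{abstract}

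\maketitle

\section{Introduction}

The Ariki-Koike algebras \cite{AK} are deformations of the group algebras of the complex reflection groups $G(\ell,1,n)$. In level $\ell=1$ they are the Iwahori-Hecke algebras of the symmetric groups. Their blocks were found by Lyle and Mathas \cite{LM}, and Fayers \cite{Fayers-weight} attached a weight to each block. Li and Tan \cite{LT} showed that a block is determined by its weight together with a core, and that a $[w:k]$-pair of blocks with $k\geq w$ is Scopes equivalent. Scopes equivalence has since been characterised by Chuang and Tan \cite{CT}.

A main reason for studying weights is the expectation that they govern decomposition numbers. In characteristic zero these numbers are known by Ariki's theorem \cite{Ariki}, and an adjustment matrix accounts for the passage to characteristic $p$. For $\ell=1$, James \cite{James} conjectured that this matrix is the identity when $n<ep$, where $e$ is the quantum characteristic. The block form of the conjecture asks only that $p$ exceed the weight. It holds in weight at most four (see \cite{Fayers-four} and the references there) and for RoCK blocks \cite{JLM}.

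Williamson \cite{Williamson} disproved the conjecture. His construction uses regular weights of $\mathrm{GL}_N$, so it needs $e\geq N$, and $N$ grows with $p$. More recently Speyer \cite{Speyer} computed a counterexample with $e=4$ and $n=24$. This leaves the question of what happens for a given $e$: the conjecture might still hold for $e=2$ or $e=3$, and for any fixed $e$ it might hold once $p$ exceeds some polynomial in the weight. We know of no earlier counterexample with $e\leq 3$, and of no $e$ for which counterexamples were known in infinitely many characteristics. In this paper we rule out both possibilities.

Our first main result (Theorem \ref{T:main}) gives absolute constants $C$ and $p_0$ with the following property. For every $e\geq2$, every multicharge of any level $\ell$, and every prime $p\geq p_0$, some block with
$$
\text{weight}\leq C\ell(\log p)^2\qquad\text{and}\qquad n\leq Ce(\log p)^2
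$$
has a non-trivial adjustment matrix in characteristic $p$. So James's conjecture fails for every $e$ and all large $p$, and any valid replacement for the bound $p>w$ must grow at least like $\exp(c\sqrt w)$ (Corollary \ref{C:James}). The construction is explicit enough to carry out by hand: Example \ref{E:Mersenne} is a counterexample with $e=2$, $n=51601$ and $p=2^{17}-1$.

Our second main result (Theorem \ref{T:RoCK}) concerns the RoCK blocks of higher level \cite{Webster}, for which Lyle \cite{Lyle} has found closed formulas for some decomposition numbers. We show that for $e=2$ and $\ell\geq7$ the same failure occurs inside RoCK blocks, in contrast with level one.

Two ideas in the proofs come from earlier work. We detect a prime as a divisor of the Euler number of a normal bundle to a smooth fibre, as Williamson did in \cite{Williamson-A5,Williamson}. We then produce large primes from products of $2\times2$ matrices, as in the appendix to \cite{Williamson} by Kontorovich, McNamara and Williamson. What is new is a way of doing this with a fixed number of residues. The affine quiver with $e$ vertices is tame, but its preinjective representations have arbitrarily large extension groups, and a chain of them gives Euler numbers that are entries of such products. Adding a suitable preprojective representation leaves these numbers unchanged and forces the resulting simple module to have level one.

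Section \ref{S:background} collects the background on quiver Hecke algebras and the affine quiver. In Section \ref{S:reducible} we construct simple modules that become reducible modulo prescribed primes. In Section \ref{S:blocks} we place these modules in blocks of small weight and prove the main theorems.

Throughout, $e\geq2$ and $\ell\geq1$ are integers, and $\Z/e\Z$ is identified with $\{0,\dotsc,e-1\}$. Varieties and quiver representations are over $\C$, and sheaves are taken in the classical topology.

\section{Quiver Hecke algebras and the affine quiver}\label{S:background}

In this section we state the known results that we use, and prove one preliminary lemma.

\subsection{Blocks, weights and adjustment matrices}

Let $\FF$ be a field, let $q\in\FF^\times$ have quantum characteristic $e$, and let $\br=(r_1,\dotsc,r_\ell)\in\Z^\ell$. Write $\HH_n$ for the Ariki-Koike algebra with parameters $q$ and $q^{r_1},\dotsc,q^{r_\ell}$. When $q=1$, so that $e$ is the characteristic of $\FF$, we mean the degenerate algebra; in level one this is the group algebra of the symmetric group.

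A block of $\HH_n$ is labelled by the vector $\beta=(\beta_i)_{i\in\Z/e\Z}$, where $\beta_i$ is the number of $i$-nodes of any multipartition in the block. Let $\Lambda_i$ be the number of $j$ with $r_j\equiv i \pmod e$. The weight of the block is
\begin{equation}\label{E:weight}
\wt(\beta)=\sum_{i}\Lambda_i\beta_i-\tfrac12\sum_{i}(\beta_i-\beta_{i+1})^2 .
\end{equation}
This is the definition of \cite{Fayers-weight}, which agrees with that of \cite{LT}.

Let $R_\beta$ be the quiver Hecke algebra \cite{KL,Rouquier} over $\Z$ of the cyclic quiver with $e$ vertices. Its generators are $y_1,\dotsc,y_n$, $\psi_1,\dotsc,\psi_{n-1}$ and idempotents $1_\bi$, where $\bi=(i_1,\dotsc,i_n)$ runs over the words of content $\beta$. Reorienting the quiver gives an isomorphic algebra, by changing signs of the elements $\psi_a1_\bi$. There is also an automorphism that reverses all words.

Let $R^\Lambda_\beta$ be the quotient of $R_\beta$ by the elements $y_1^{\Lambda_{i_1}}1_\bi$. By \cite{BK-iso}, the block labelled by $\beta$ is isomorphic to $\FF\otimes R^\Lambda_\beta$. The {\em adjustment matrix} records the composition factors of the reductions to $\FF$ of lattices in the simple $\Q\otimes R^\Lambda_\beta$-modules. The decomposition matrix over $\FF$ is the product of the one in characteristic zero and the adjustment matrix \cite[\S5.6]{BK-graded}. Since decomposition matrices have linearly independent columns, the two agree only when the adjustment matrix is the identity.

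\begin{Def}
A prime $p$ is {\em bad} for the block $(\Lambda,\beta)$ if a lattice in some simple $\Q\otimes R^\Lambda_\beta$-module is reducible modulo $p$.
\end{Def}

We shall recognise modules of the cyclotomic quotient as follows.

\begin{thm}[{\cite[Section 2]{LV}}]\label{T:LV}
A graded simple $\Q\otimes R_\beta$-module $D$ factors through $\Q\otimes R^\Lambda_\beta$ if and only if, for each $i$, we have $1_\bi D=0$ whenever $\bi$ begins with $\Lambda_i+1$ copies of $i$.
\end{thm}

\subsection{The affine quiver}\label{SS:quiver}

Let $\Gamma$ be the quiver with vertices $0,\dotsc,e-1$, arrows $i\to i+1$ for $0\leq i\leq e-2$, and one further arrow $0\to e-1$. This is an acyclic orientation of the cycle. For $e=2$ it is the Kronecker quiver. Write $S_i$ for the simple representations and $\tau$ for the Auslander-Reiten translation. The {\em defect} of a representation $X$ is $\partial X=\dim X_0-\dim X_{e-1}$.

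We use the following standard facts (see \cite{DR}).
\begin{itemize}
\item An indecomposable representation has defect $-1$, $0$ or $1$, and is then called preprojective, regular or preinjective respectively. The same words apply to direct sums of indecomposables of one kind.
\item Subrepresentations of preprojectives are preprojective, and quotients of preinjectives are preinjective.
\item A subrepresentation of a regular representation has defect at most $0$, with equality only if it is regular.
\item If $P$ is preprojective and $I$ is preinjective, then $\Hom(I,P)=0=\Ext^1(P,I)$. A non-regular indecomposable $Z$ has $\End(Z)=\C$ and $\Ext^1(Z,Z)=0$.
\item $\Ext^1(X,Y)$ is dual to $\Hom(\tau^{-1}Y,X)$.
\end{itemize}

Three families of representations will appear.

For $z\in\C^\times$, let $U_z$ have $\C$ at each vertex, with the further arrow acting by $z$ and the others by $1$. The regular subrepresentations of a direct sum of distinct $U_z$'s are the sums of some of the summands. The Euler form shows that $\Hom(P,U_z)$ and $\Hom(U_z,I)$ are non-zero for all non-zero preprojective $P$ and preinjective $I$.

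For $d\geq0$, let $I_d$ be the indecomposable preinjective with dimension vector $(d+1,\dotsc,d+1,d)$. It is obtained from the Kronecker representation of dimension $(d+1,d)$ by inserting identity maps. This insertion is fully faithful and preserves the Euler form. Hence, for every $e$,
\begin{equation}\label{E:I}
\begin{aligned}
\dim\Hom(I_d,I_{d'})&=\max(0,d-d'+1),\\
\dim\Ext^1(I_d,I_{d'})&=\max(0,d'-d-1).
\end{aligned}
\end{equation}

Let $P_0$ be the projective cover of $S_0$, with dimension vector $(1,\dotsc,1,2)$, and let $P_j=\tau^{-j}P_0$. Since $P_0$ is projective, we have
\begin{equation}\label{E:P}
\Hom(P_j,P_{j'})=0=\Ext^1(P_{j'},P_j)\qquad(j>j').
\end{equation}
On a dimension vector $v$ of defect $-1$, the inverse Coxeter transformation acts by $v\mapsto(v_1+1,\dotsc,v_{e-1}+1,v_1+2)$. By induction, the dimension vector of $P_j$ is weakly increasing, $\dim P_j$ increases strictly with $j$, and
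\begin{equation}\label{E:dimP}
j+1\leq\dim(P_j)_i\leq 2j+2\qquad\text{for all }i.
\end{equation}

\begin{lem}\label{L:onto}
Let $U$ be a direct sum of $t$ distinct $U_z$'s.
\begin{enumerate}
\item Every non-zero map from a preinjective representation to $I_d$ is surjective.
\item If $t=d+1$, then $I_d$ is a quotient of $U$.
\item If $P$ is an indecomposable preprojective with $\dim P_i>t$ at some vertex $i$, then $U$ is a quotient of $P$.
\end{enumerate}
\end{lem}

\begin{proof}\hfill
\begin{enumerate}
\item The image has defect at least $1$. The cokernel is therefore preinjective of defect at most $0$, so it is zero.
\item Take a map $U\to I_d$ that is non-zero on every summand. If it is not surjective, then its image has defect at most $0$. Its kernel then has defect at least $0$, so it is a sum of some of the $U_z$'s, and hence zero. This contradicts $\dim U_{e-1}>\dim (I_d)_{e-1}$.
\item Take a map $P\to U$ all of whose components are non-zero. It is not injective, so its kernel has defect at most $-1$ and its image has defect at least $0$. The image is thus a sum of some of the $U_z$'s, and so it is all of $U$.\qedhere
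\end{enumerate}
\end{proof}

\subsection{Flags of subrepresentations}

Fix a graded vector space $V$ of dimension vector $\beta$. Let $E$ be the space of representations of $\Gamma$ on $V$, with its action of $G=\prod_i\mathrm{GL}(V_i)$. A {\em flag type} is a sequence $\gamma=(\gamma^1,\dotsc,\gamma^t)$ of dimension vectors with sum $\beta$. Let $\widetilde E_\gamma$ be the variety of pairs consisting of a point of $E$ and a flag of subrepresentations $0=V^0\subseteq\dotsb\subseteq V^t=V$ whose factors $\gr^c=V^c/V^{c-1}$ have dimension vectors $\gamma^c$. It is a vector bundle over a partial flag variety, and the projection $\pi_\gamma:\widetilde E_\gamma\to E$ is proper. Put $\LL_\gamma=R\pi_{\gamma*}\Z$.

For a word $\bi$, let $\LL_\bi$ be the complex attached to composition series with factors $S_{i_1},\dotsc,S_{i_n}$, read from the top. Let $\LL=\bigoplus_\bi\LL_\bi$, with the usual shifts.

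Every $\LL_\gamma$ is, up to shift, a direct summand of $\LL$. Indeed, as $\Gamma$ is acyclic, each factor $\gr^c$ has a canonical filtration whose pieces are supported at single vertices. Choosing complete flags in these pieces gives an iterated projective bundle $\widetilde E_\bi\to\widetilde E_\gamma$ for a suitable word $\bi$.

\begin{thm}[{\cite{VV}; over $\Z$, \cite{Maksimau}}]\label{T:VV}
There is an isomorphism of graded rings $R_\beta\cong\Ext_G^*(\LL,\LL)$ under which $1_\bi$ is the projection onto $\LL_\bi$.
\end{thm}

The conormal vectors to the orbit of $X\in E$ are the ways of extending $X$ to a module $M$ over the preprojective algebra of $\Gamma$. By \cite{Ringel}, these correspond to the homomorphisms $\xi:\tau^{-1}X\to X$, with the reversed arrows acting through $\xi$. In particular,
\begin{equation}\label{E:top}
\Hom(M,S_i)=\Hom_\Gamma(\coker\xi,S_i).
\end{equation}

\begin{thm}[{\cite[Theorem 13.3]{Lusztig}}]\label{T:SS}
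If $M$ lies in the singular support of $\Q\otimes\LL_\bi$, then $M$ has a composition series with factors $S_{i_1},\dotsc,S_{i_n}$, read from the top.
\end{thm}

\section{Simple modules that become reducible}\label{S:reducible}

In this section we attach an $R_\beta$-module to a representation of $\Gamma$, and compute Euler numbers that control its reductions modulo primes.

\subsection{The module attached to a representation}

Let $X\in E$, with orbit $O$. Let $\Sigma$ be a small neighbourhood of $X$ in an affine subspace complementary to $T_XO$, so that the action map $G\times\Sigma\to E$ is smooth. Write $\iota:\{X\}\to\Sigma$ for the inclusion. For each equivariant complex $\mathcal K$ on $E$ there is a natural map
$$
\varphi_{\mathcal K}:H^*(\iota^!(\mathcal K|_\Sigma))\longrightarrow H^*(\iota^*(\mathcal K|_\Sigma)).
$$
Let $H(X)$ be the target of $\varphi_\LL$ modulo torsion, and let $D(X)$ be the image of $\varphi_\LL$ in $H(X)$. By Theorem \ref{T:VV} and naturality, $D(X)\subseteq H(X)$ are graded $R_\beta$-modules.

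\begin{lem}\label{L:simple}
Suppose that $D(X)\neq0$.
\begin{enumerate}
\item The module $\Q\otimes D(X)$ is simple.
\item If there is a map $\xi:\tau^{-1}X\to X$ with $\dim\Hom(\coker\xi,S_i)\leq\Lambda_i$ for all $i$, then $D(X)$ is an $R^\Lambda_\beta$-module.
\end{enumerate}
\end{lem}

\begin{proof}\hfill
\begin{enumerate}
\item By the decomposition theorem, $\Q\otimes\LL$ is a sum of shifted simple equivariant perverse sheaves. The only such sheaf with support $\overline O$ is $\IC(O)$, since $\mathrm{Aut}(X)$ is connected. For $\IC(O)$, the map $\varphi$ is an isomorphism of one-dimensional spaces. For any other, it vanishes, because the stalk and costalk at $X$ on $\Sigma$ lie in disjoint ranges of degrees. Thus $\Q\otimes D(X)$ is the multiplicity space of $\IC(O)$. The algebra $\Q\otimes\Ext_G^*(\LL,\LL)$ contains all endomorphisms of this space, so the module is simple.

\item Suppose that $1_\bi D(X)\neq0$. By the proof of (1), a shift of $\IC(O)$ is a summand of $\Q\otimes\LL_\bi$. So the singular support of $\Q\otimes\LL_\bi$ contains the conormal bundle of $O$, and in particular the module $M$ defined by $\xi$. If $\bi$ begins with $m$ copies of $i$, then $S_i^{\oplus m}$ is a quotient of $M$ by Theorem \ref{T:SS}. Hence $m\leq\Lambda_i$ by \eqref{E:top}. Now apply Theorem \ref{T:LV}, noting that $D(X)$ is torsion-free.\qedhere
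\end{enumerate}
\end{proof}

Since $\pi_\gamma$ is equivariant, it is transversal to $\Sigma$. Thus $\widetilde\Sigma_\gamma=\pi_\gamma^{-1}(\Sigma)$ is smooth.

\begin{Def}
A flag type $\gamma$ is {\em balanced at $X$} if the reduced fibre $F_\gamma=\pi_\gamma^{-1}(X)$ is smooth and connected, and its normal bundle in $\widetilde\Sigma_\gamma$ has rank $\dim F_\gamma$. The integral over $F_\gamma$ of the top Chern class of this bundle is the {\em Euler number} of $\gamma$.
\end{Def}

\begin{prop}\label{P:criterion}
Suppose that $\gamma'$ and $\gamma$ are balanced at $X$, with Euler numbers $1$ and $N\neq0$. Then $D(X)\neq0$, and $\FF_p\otimes D(X)$ is reducible for every prime $p$ dividing $N$.
\end{prop}

\begin{proof}
By proper base change, $\varphi_{\LL_\gamma}$ is the map $H^*(\widetilde\Sigma_\gamma,\widetilde\Sigma_\gamma\setminus F_\gamma)\to H^*(F_\gamma)$. Under the Thom isomorphism, this is multiplication by the top Chern class of the normal bundle. Its image is therefore $N\Z$ inside the top cohomology group $\Z$ of $F_\gamma$.

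As $\LL_\gamma$ is a summand of $\LL$ up to shift, the inclusion of abelian groups $D(X)\to H(X)$ has the inclusion $N\Z\to\Z$ as a direct summand. In the same way, $\gamma'$ shows that it has the identity map of $\Z$ as a direct summand. So the homomorphism of $R_\beta$-modules $\FF_p\otimes D(X)\to\FF_p\otimes H(X)$ is neither injective nor zero. Its kernel is a non-zero proper submodule.
\end{proof}

\subsection{Ordered sums}

\begin{Def}
A representation $X=\bigoplus_aZ_a\otimes M_a$, where the $M_a$ are vector spaces and $a$ runs over an interval of integers, is an {\em ordered sum} if:
\begin{itemize}
\item the list $(Z_a)$ consists of indecomposable preinjectives of strictly increasing dimension, followed by indecomposable preprojectives of strictly decreasing dimension;
\item $\Hom(Z_a,Z_b)=0=\Ext^1(Z_b,Z_a)$ whenever $a<b$.
\end{itemize}
Write $X_{<a}=\bigoplus_{b<a}Z_b\otimes M_b$, and define $X_{\leq a}$ similarly. A subrepresentation is {\em standard} if it equals $X_{<a}\oplus Z_a\otimes M'$ for some $a$ and some subspace $M'\subseteq M_a$.
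\end{Def}

\begin{lem}\label{L:standard}
Let $X$ be an ordered sum. A subrepresentation of $X$ with the same dimension vector as a standard one is standard.
\end{lem}

\begin{proof}
Let $Y\subseteq X$ have the dimension vector of $X_{<a}\oplus Z_a^{\oplus m}$. Refine the filtration $(X_{\leq b})$ so that each factor is a single copy of some $Z_b$. The induced filtration of $Y$ has factors that are subrepresentations of these copies.

Suppose first that $Z_a$ is preinjective, and let $c=\partial Y=m+\sum_{b<a}\dim M_b$. A subrepresentation of $Z_b$ has defect at most $0$, unless it is the whole of a preinjective $Z_b$, when it has defect $1$. So at least $c$ factors of $Y$ are whole preinjective summands. But $\dim Y$ is the sum of the dimensions of the $c$ smallest preinjective summands. Hence the non-zero factors of $Y$ are exactly all the copies of the $Z_b$ with $b<a$, together with $m$ copies of $Z_a$. It follows that $X_{<a}\subseteq Y\subseteq X_{\leq a}$, and that $Y/X_{<a}$ is an iterated extension of copies of $Z_a$. Since $\Ext^1(Z_a,Z_a)=0$ and $\End(Z_a)=\C$, we get $Y/X_{<a}=Z_a\otimes M'$ for a subspace $M'$.

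If $Z_a$ is preprojective, apply the same argument to $X/Y$. Here a quotient of $Z_b$ has defect at least $0$, unless it is the whole of a preprojective $Z_b$.
\end{proof}

Let $\gamma$ be the type of a flag of standard subrepresentations. By Lemma \ref{L:standard}, $F_\gamma$ is a product of partial flag varieties of the spaces $M_a$. Each factor $\gr^c$ is a family of representations over $F_\gamma$ of the form $\bigoplus_aZ_a\otimes\mathcal M_a^c$, where the $\mathcal M_a^c$ are tautological bundles. So the spaces $\Hom(\gr^c,\gr^{c'})$ and $\Ext^1(\gr^c,\gr^{c'})$ form vector bundles on $F_\gamma$.

\begin{prop}\label{P:normal}
In the $K$-theory of $F_\gamma$, the normal bundle of $F_\gamma$ in $\widetilde\Sigma_\gamma$ equals $\sum_c\Ext^1(\gr^c,\gr^c)$.
\end{prop}

\begin{proof}
Put
$$
h_{cc'}=\sum_i\Hom_\C(\gr^c_i,\gr^{c'}_i),\qquad k_{cc'}=\sum_{i\to j}\Hom_\C(\gr^c_i,\gr^{c'}_j).
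$$
The standard resolution for quiver representations gives
$$h_{cc'}-k_{cc'}=\Hom(\gr^c,\gr^{c'})-\Ext^1(\gr^c,\gr^{c'}).$$
On $F_\gamma$, the tangent bundle of $\widetilde E_\gamma$ is $\sum_{c<c'}h_{cc'}+\sum_{c\geq c'}k_{cc'}$. The normal bundle of $\widetilde\Sigma_\gamma$ in $\widetilde E_\gamma$ is the trivial bundle with fibre $T_XO=\mathrm{Lie}(G)/\End(X)$, which is $\sum_{c,c'}\big(h_{cc'}-\Hom(\gr^c,\gr^{c'})\big)$. Subtracting, the tangent bundle of $\widetilde\Sigma_\gamma$ is
$$
\sum_{c<c'}\Hom(\gr^c,\gr^{c'})+\sum_{c\geq c'}\Ext^1(\gr^c,\gr^{c'}).
$$
If $c<c'$, $Z_a$ occurs in $\gr^c$ and $Z_b$ occurs in $\gr^{c'}$, then $a\leq b$. So the first sum is $\sum_a\sum_{c<c'}\Hom(\mathcal M_a^c,\mathcal M_a^{c'})$, the tangent bundle of $F_\gamma$. For the same reason, the terms with $c>c'$ in the second sum vanish.
\end{proof}

\subsection{Patterns and their Euler numbers}

\begin{Def}\label{D:pattern}
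A {\em pattern of length $L\geq1$} is a sequence $\nu=(\nu_0,\dotsc,\nu_L)$ of $1$'s and $3$'s with no two consecutive $1$'s. Put
$$
m_j=\tfrac12(\nu_{j-1}+\nu_j)\in\{2,3\}\quad(1\leq j\leq L),\qquad
\mu_j=\begin{cases}\nu_j+2,&\text{if }j\in\{0,L\};\\ \nu_j+3,&\text{if }0<j<L.\end{cases}
$$
Let $N(\nu)$ be the upper right entry of $\sA_{m_1}\dotsm\sA_{m_L}$, where
$$
\sA_2=\begin{pmatrix}3&1\\1&3\end{pmatrix},\qquad \sA_3=\begin{pmatrix}36&20\\36&36\end{pmatrix}.
$$
\end{Def}

Note that $N(\nu)>0$ and $\mu_j\leq6$.

\begin{thm}\label{T:reducible}
Let $\nu$ be a pattern of length $L$. Let $X$ be an ordered sum containing consecutive terms $Z_0\otimes M_0,\dotsc,Z_L\otimes M_L$ such that
$$\dim M_j=\mu_j\quad(0\leq j\leq L),\qquad\dim\Ext^1(Z_{j-1},Z_j)=m_j\quad(1\leq j\leq L).$$
Then $\Q\otimes D(X)$ is simple, and $\FF_p\otimes D(X)$ is reducible for every prime $p$ dividing $N(\nu)$.
\end{thm}

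\begin{proof}
Let $\gamma'$ be the type of the flag $(X_{\leq a})$. Its fibre is a point, and its normal bundle is zero by Proposition \ref{P:normal}. So $\gamma'$ is balanced with Euler number $1$. By Lemma \ref{L:simple} and Proposition \ref{P:criterion}, it remains to find a balanced type with Euler number $N(\nu)$.

Choose subspaces $M_j'\subseteq M_j$ of dimension $2$ for $1\leq j\leq L$, and $M_j''\subseteq M_j$ of codimension $2$ for $0\leq j<L$, with $M'_j\subseteq M''_j$ when both are defined. In the flag $(X_{\leq a})$, delete the steps $X_{\leq j}$ for $0\leq j<L$, and insert the steps $X_{<j}\oplus Z_j\otimes M'_j$ and $X_{<j}\oplus Z_j\otimes M''_j$. Let $\gamma$ be the type of the resulting flag.

Then $F_\gamma=F_0\times\dotsb\times F_L$, where $F_j$ parametrises the subspaces chosen in $M_j$. The Grassmannians $F_0$ and $F_L$ have dimensions $2\nu_0$ and $2\nu_L$, and $\dim F_j=4\nu_j$ for $0<j<L$. Thus $\dim F_\gamma=4\sum_jm_j$.

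Put $Q_j=M_j/M_j''$. The only factors of the flag with self-extensions are the $Z_{j-1}\otimes Q_{j-1}\oplus Z_j\otimes M_j'$. By Proposition \ref{P:normal}, the normal bundle has class
$$
\sum_{j=1}^L m_j\Hom(Q_{j-1},M_j').
$$
Its rank is $4\sum_jm_j$, so $\gamma$ is balanced. Let $x^{(j)}$ and $y^{(j)}$ be the pairs of Chern roots of $Q_j$ and $(M'_j)^*$ respectively, and put $\rho(x,y)=\prod_{a,b=1}^2(x_a+y_b)$. The Euler number is
\begin{equation}\label{E:integral}
\int_{F_\gamma}\ \prod_{j=1}^L\rho(x^{(j-1)},y^{(j)})^{m_j}.
\end{equation}

We evaluate this one factor $F_j$ at a time. Counting degrees from $F_0$ onwards shows that only the component of bidegree $(2\nu_{j-1},2\nu_j)$ of the $j$-th factor contributes. For a symmetric polynomial $f$ of degree $2k$ in two variables, let $f_0$ and $f_1$ be the coefficients in $f$ of the Schur polynomials $s_{(k,k)}$ and $s_{(k+1,k-1)}$. If $f$ has degree $2\nu_0$, then $\int_{F_0}f=f_0$, and similarly for $F_L$.

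For $0<j<L$, the variety $F_j$ is the zero locus of a transversal section of $\Hom(M_j',Q_j)$ on a product of two Grassmannians. So its class is $\rho(x^{(j)},y^{(j)})$. The component of $\rho$ of bidegree $(2,2)$ is $s_{(2)}(x)s_{(1,1)}(y)+s_{(1,1)}(x)s_{(2)}(y)$. If $f$ and $g$ have degree $2\nu_j$, Pieri's rule now gives
$$
\int_{F_j}f(y^{(j)})\,g(x^{(j)})=f_0g_1+f_1g_0 .
$$
Hence \eqref{E:integral} is the upper left entry of $\sC_1\sJ\sC_2\sJ\dotsm\sJ\sC_L$. Here $\sJ=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, and for $a,b\in\{0,1\}$ the $(a,b)$-entry of $\sC_j$ is the coefficient of
$$s_{(\nu_{j-1}+a,\,\nu_{j-1}-a)}(x)\,s_{(\nu_j+b,\,\nu_j-b)}(y)$$
in $\rho(x,y)^{m_j}$.

To find these coefficients, set $x_1x_2=y_1y_2=1$, so that Schur polynomials become irreducible characters of $\SL_2$. Put $u=s_{(2)}(x)$, $v=s_{(2)}(y)$ and $\theta=(x_1+x_2)(y_1+y_2)$. The components of $\rho$ of degrees $0,\dotsc,4$ in $x$ become
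$$
1,\quad\theta,\quad u+v,\quad\theta,\quad 1,
$$
and $\theta^2=(1+u)(1+v)$. We work modulo the span of the irreducible characters of $\SL_2\times\SL_2$ other than $1$, $u$, $v$ and $uv$. Then $u^2\equiv1+u$ and $u^3\equiv1+3u$, and likewise for $v$.

If $m_j=2$, the required component is
$$
2(u+v)+\theta^2=1+3u+3v+uv.
$$
If $m_j=3$, it is $6(u+v)+6\theta^2+6\theta^2(u+v)+(u+v)^3$. We have
$$
\theta^2(u+v)\equiv2+3u+3v+4uv,\qquad (u+v)^3\equiv2+6u+6v+6uv,
$$
so this component is congruent to $20+36u+36v+36uv$. In both cases $\sC_j\sJ=\sA_{m_j}$. Therefore \eqref{E:integral} equals $N(\nu)$.
\end{proof}

\begin{rem}
Euler numbers of this kind count flags of subspaces in general representations of wild quivers; compare \cite{DSW}. Here the wild quiver is a chain with $m_j$ arrows at the $j$-th link.
\end{rem}

\begin{lem}\label{L:primes}
There are constants $C_0$ and $p_0$ such that every prime $p\geq p_0$ divides $N(\nu)$ for some pattern $\nu$ of length at most $C_0\log p$.
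\end{lem}

\begin{proof}
The matrices $g=\sA_2^2/8$ and $h=\sA_3/24$ lie in $\SL_2(\Z[1/6])$. Their traces are $5/2$ and $3$, so both are semisimple of infinite order. Their eigenvectors are $(1,\pm1)$ and $(\sqrt5,\pm3)$ respectively. The Zariski closure of $\langle g,h\rangle$ thus contains two maximal tori that lie in no common Borel subgroup, so it is $\SL_2$.

By strong approximation \cite{MVW}, $g$ and $h$ generate $\SL_2(\FF_p)$ for all large $p$. By \cite[Theorem 1]{SGV}, the Cayley graphs of the reductions modulo primes of a finitely generated Zariski dense subgroup of $\SL_2(\Z[1/6])$ are expanders. So there is $c\in(0,1)$, independent of $p$, such that
$$\|f-gf\|^2+\|f-hf\|^2\geq9c\|f\|^2$$
for every function $f$ of mean zero on $\SL_2(\FF_p)$. For the operator $T=(1+g+h)/3$ this gives
$$
\|Tf\|^2=\|f\|^2-\tfrac19\big(\|f-gf\|^2+\|f-hf\|^2+\|gf-hf\|^2\big)\leq(1-c)\|f\|^2 .
$$
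Apply $T^t$ to the characteristic function of the identity. Once $(1-c)^{t/2}<p^{-3}$, the result is positive everywhere. Hence every element of $\SL_2(\FF_p)$ is a product of $O(\log p)$ factors $g$ and $h$, with no inverses.

Expressing $g^{-1}$ in this way, we obtain a non-empty product of $O(\log p)$ factors $\sA_2^2$ and $\sA_3$ that is scalar modulo $p$. Build $\nu$ by starting with $\nu_0=3$, and appending $1,3$ for each factor $\sA_2^2$ and $3$ for each factor $\sA_3$. Then $p$ divides $N(\nu)$.
\end{proof}

\section{Blocks of Ariki-Koike algebras}\label{S:blocks}

In this section we choose the ordered sum $X$ so that $D(X)$ belongs to a block of small weight.

Fix a pattern $\nu$ of length $L$, and define
$$d_0=0,\qquad d_j=d_{j-1}+m_j+1\quad(1\leq j\leq L).$$
Then $d_j-d_{j-1}\geq3$ and $d_L\leq4L$. In a direct sum $\bigoplus_jZ_j^{\oplus\mu_j}$ we arrange the summands into at most six {\em chains}: the $c$-th chain consists of the $c$-th copy of $Z_j$ for each $j$ with $\mu_j\geq c$.

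\begin{prop}\label{P:level one}
Let $Y=\bigoplus_{j=0}^LI_{d_j}^{\oplus\mu_j}$. Let $t$ be the sum of the numbers $d+1$, taken over the largest members $I_d$ of the chains of $Y$. Choose $s\geq0$ so that $P_{s+1}$ has dimension greater than $t$ at some vertex, and let $\beta$ be the dimension vector of
$$
X=Y\oplus P_s\oplus P_{s-1}\oplus\dotsb\oplus P_0 .
$$
If $\Lambda_0\geq1$, then every prime dividing $N(\nu)$ is bad for the block $(\Lambda,\beta)$.
\end{prop}

\begin{proof}
By \eqref{E:I} and \eqref{E:P}, $X$ is an ordered sum, and $\dim\Ext^1(I_{d_{j-1}},I_{d_j})=m_j$. So Theorem \ref{T:reducible} applies. By Lemma \ref{L:simple}(2), it suffices to construct $\xi:\tau^{-1}X\to X$ with cokernel $P_0$, since $P_0$ has simple top $S_0$. We define $\xi$ on one summand of $\tau^{-1}X$ at a time.

For $j<s$, map $\tau^{-1}P_j$ identically onto $P_{j+1}$.

Suppose that $I_d$ and $I_{d'}$ are consecutive members of a chain, with $d<d'$. The space $\Hom(\tau^{-1}I_{d'},I_d)$ is dual to $\Ext^1(I_d,I_{d'})$, which is non-zero because $d'\geq d+3$. By Lemma \ref{L:onto}(1), we can map $\tau^{-1}I_{d'}$ onto $I_d$.

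The summands of $Y$ not yet covered are the largest members of the chains. By Lemma \ref{L:onto}(2), their direct sum is a quotient of a sum of $t$ distinct $U_z$'s. By Lemma \ref{L:onto}(3), it is therefore a quotient of $\tau^{-1}P_s=P_{s+1}$. We take this surjection as the component of $\xi$ on $\tau^{-1}P_s$.

Let $\xi$ vanish on the remaining summands. Its image is $Y\oplus P_s\oplus\dotsb\oplus P_1$, as required.
\end{proof}

\begin{rem}
The summand $P_0\oplus\dotsb\oplus P_s$ is a truncated projective module over the preprojective algebra. Such modules, and the ordering of summands used above, are familiar from the theory of affine Mirkovi\'c-Vilonen polytopes \cite{BKT}.
\end{rem}

We can now prove the first main theorem.

\begin{thm}\label{T:main}
There are absolute constants $C$ and $p_0$ such that the following holds. For all $e\geq2$, $\ell\geq1$ and $\br\in\Z^\ell$, every prime $p\geq p_0$ is bad for some block of $\HH_n$ of weight at most $C\ell(\log p)^2$, where $n\leq Ce(\log p)^2$.
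\end{thm}

\begin{proof}
After shifting all residues we may assume that $\Lambda_0\geq1$. By Lemma \ref{L:primes}, $p$ divides $N(\nu)$ for a pattern $\nu$ of length $L\leq C_0\log p$. In Proposition \ref{P:level one} we have $t\leq6(4L+1)$, and by \eqref{E:dimP} we may take $s=t$. Using \eqref{E:dimP} again, we get
$$
\beta_i\leq(s+1)(s+2)+6(L+1)(4L+1)\leq1100L^2
$$
for all $i$. Thus $n\leq1100eL^2$, and $\wt(\beta)\leq1100\ell L^2$ by \eqref{E:weight}.
\end{proof}

\begin{cor}\label{C:James}
Let $\ell=1$ and $e\geq2$.
\begin{enumerate}
\item Let $p$ be a prime exceeding an absolute constant, and let $\FF$ have characteristic $p$. Then there is a block of some $\HH_n$, with $n<ep$ and of weight less than $p$, whose adjustment matrix is not the identity.
\item Let $f$ be a non-decreasing function such that, for every $w$, no prime $p>f(w)$ is bad for a block of weight $w$. Then $f(w)\geq\exp(c\sqrt w)$ for all large $w$, where $c>0$ is an absolute constant.
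\end{enumerate}
\end{cor}

\begin{proof}
Part (1) follows from Theorem \ref{T:main}, as $C(\log p)^2<p$ for large $p$. For part (2), put $x=\exp(\sqrt{w/C})$ and choose a prime $p$ with $x/2\leq p\leq x$. If $w$ is large, then $p$ is bad for a block of weight at most $w$. Hence $f(w)\geq p\geq x/2$.
\end{proof}

Since the constants do not depend on $e$, we may take $e=p$. So for every large prime $p$, James's conjecture fails for a $p$-block of a symmetric group of weight $O((\log p)^2)$.

The next example does not use Lemma \ref{L:primes}.

\begin{eg}\label{E:Mersenne}
For an alternating pattern $\nu=(1,3,1,3,\dotsc)$, all $m_j$ equal $2$. As $\sA_2$ has eigenvalues $4$ and $2$, we get
$$N(\nu)=2^{L-1}(2^L-1).$$
Take $L=17$, so that the prime $p=2^{17}-1=131071$ divides $N(\nu)$. Let $e=2$ and $\ell=1$. Then $d_j=3j$ and
$$(\mu_0,\dotsc,\mu_{17})=(3,6,4,6,4,\dotsc,6,4,5).$$
Thus $\sum_j\mu_j=88$ and $\sum_j\mu_jd_j=2271$, so $Y$ has dimension vector $(2359,2271)$.

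Five of the chains end at $I_{51}$ and one ends at $I_{45}$, so $t=306$. Since $P_j$ has dimension vector $(2j+1,2j+2)$, we may take $s=152$. This gives
$$
\beta=(2359,2271)+(153^2,\,153\cdot154)=(25768,25833).
$$
Hence $n=51601$ and $\wt(\beta)=25768-65^2=21543$. The block has $2$-core $(130,129,\dotsc,1)$. At $q=-1$, its decomposition matrix in characteristic $131071$ differs from that in characteristic zero, although here even $p>n$.
\end{eg}

We turn to RoCK blocks. For $e=2$, the RoCK blocks of \cite{Webster} are the blocks whose Scopes equivalence class is infinite. In level one, no prime exceeding the weight is bad for such a block \cite{JLM}.

\begin{thm}\label{T:RoCK}
Let $e=2$, $\ell\geq7$ and $\br=(0,\dotsc,0)$. With $C$ and $p_0$ as in Theorem \ref{T:main}, every prime $p\geq p_0$ is bad for a RoCK block of weight at most $C\ell(\log p)^2$.
\end{thm}

\begin{proof}
Let $K_d$ be the indecomposable Kronecker representation with dimension vector $(d,d+1)$. Then $P_j=K_{2j+1}$, $\tau^{-1}K_d=K_{d+2}$, and $\dim\Ext^1(K_d,K_{d'})=\max(0,d-d'-1)$. The space $\Hom(K_{d'},K_d)$ consists of the binary forms of degree $d-d'$. A form with simple roots in $\C^\times$ defines an injection whose cokernel is the sum of the corresponding $U_z$'s.

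Take $\nu$ as in Lemma \ref{L:primes}. For a large integer $s$, put $a=2s+3$ and
$$
Y=\bigoplus_{j=0}^LK_{a+d_L-d_j}^{\oplus\mu_j},\qquad X=Y\oplus P_s^{\oplus\ell}\oplus\dotsb\oplus P_0^{\oplus\ell}.
$$
This is an ordered sum to which Theorem \ref{T:reducible} applies. Let $\beta$ be its dimension vector. To show that $p$ is bad for $(\Lambda,\beta)$, we construct $\xi$ with cokernel $P_0^{\oplus\ell}$ and apply Lemma \ref{L:simple}(2).

As before, $\tau^{-1}P_j^{\oplus\ell}$ maps identically onto $P_{j+1}^{\oplus\ell}$ for $j<s$. This leaves $\tau^{-1}P_s^{\oplus\ell}=K_a^{\oplus\ell}$ and $\tau^{-1}Y$. For each chain of $Y$, map one copy of $K_a$ into its smallest member. For consecutive members $K_{d'}$ and $K_d$ with $d'<d$, map $\tau^{-1}K_{d'}$ into $K_d$. Choose all these binary forms to have simple roots in $\C^\times$, with no root used twice.

We obtain an injection $Y'\to Y$, where $Y'$ is a sum of $K_d$'s with $d\geq a$. Its cokernel $U$ is a sum of at most $6d_L$ distinct $U_z$'s. At most six copies of $K_a$ have been used. For $s$ large, a seventh copy maps onto $U$ by Lemma \ref{L:onto}(3), and this map lifts to $Y$ because $\Ext^1(K_a,Y')=0$. Hence $Y$ lies in the image of $\xi$, as required.

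Put $r=\sum_j\mu_j$ and $u=\beta_1-\beta_0=\ell(s+1)+r$. We have $\beta_0=\ell(s+1)^2+\sum_j\mu_j(a+d_L-d_j)$. So by \eqref{E:weight},
$$
w:=\wt(\beta)=\ell\beta_0-u^2=\ell\sum_j\mu_j(d_L-d_j+1)-r^2\leq60\ell L^2 ,
$$
and $w$ does not depend on $s$.

Apply the simple reflections $s_0,s_1,s_0,\dotsc$ in turn to this block. This gives an infinite sequence of distinct blocks, in which consecutive terms form $[w:k]$-pairs with $k=\ell+2u,\ 2\ell+2u,\ 3\ell+2u,\dotsc$. For $s$ large, all these values of $k$ are at least $w$. By \cite[Theorem 4.11]{LT}, the blocks in the sequence are then Scopes equivalent, so our block is RoCK.
\end{proof}

\begin{rem}
We have not determined how fast the largest bad prime grows with the weight; Corollary \ref{C:James} is only a lower bound. The constants $C$ and $p_0$ come from a spectral gap and are not made explicit, and we expect that there are much smaller counterexamples for $e=2$ than Example \ref{E:Mersenne}. Finally, we do not know whether Theorem \ref{T:RoCK} holds for $e>2$, or for $2\leq\ell\leq6$.
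\end{rem}

\end{document}
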